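\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,esint,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Hamiltonian stationary graphs with rough angle]{The Hamiltonian stationary equation with rough angle: rectifiability and failure of partial regularity}
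\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $C^{1,1}$ critical points $u$ of the area of a gradient graph in an almost K\"ahler manifold. Bhattacharya, Orriols and Skorobogatova showed that the singular set has dimension at most $n-5$ if the Lagrangian angle lies in $W^{1,2}$. Assuming only that the angle has small mean oscillation, we prove that the singular set is $(n-5)$-rectifiable with locally finite Minkowski content, and that $D^3u$ is locally in weak $L^5$. Both estimates are optimal. We also determine when a hypothesis on the angle is needed in $\C^n$. For $n=2$ every $C^{1,1}$ critical point is smooth. For each $n\ge3$ there are $C^{1,1}$ critical points which are nowhere $C^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a Darboux chart of an almost K\"ahler manifold $(M^{2n},\omega,J,g)$, a Lagrangian Lipschitz graph takes the form $L_u=\{(x,Du(x)):x\in\cU\}$ with $u\in C^{1,1}(\cU)$. Its area is an integral $\int f(x,Du,D^2u)\,dx$. We call $u$ a \emph{critical point} if
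\begin{equation}\label{EL}
\int_\cU f_A(x,Du,D^2u):D^2\eta+f_p(x,Du,D^2u)\cdot D\eta=0\qquad\text{for all }\eta\in C_c^\infty(\cU).
\end{equation}
In $\C^n$ this is the variational Hamiltonian stationary equation of Chen--Warren \cite{CW},
\begin{equation}\label{flat}
\partial_{ij}\Big(\sqrt{\det(I+(D^2u)^2)}\,\big(I+(D^2u)^2\big)^{-1}D^2u\Big)^{ij}=0 .
\end{equation}
For smooth $u$ it says that the Lagrangian angle $\beta=\tr\arctan D^2u$ is harmonic on $L_u$. For $u\in C^{1,1}$ the angle is merely bounded and measurable.

Bhattacharya--Orriols--Skorobogatova \cite[Theorem 1.1]{BOS} assume that $\beta$ is a $W^{1,2}$ solution of the corresponding second-order equation. They prove that $u$ is then smooth outside a closed set of Hausdorff dimension at most $n-5$, and they construct a singular cone in $\C^5$. This leaves two questions. What are the size and structure of the singular set in the critical dimension? Is the hypothesis on the angle needed?

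\subsection{Main results}
Throughout, $n\ge2$. Our first theorem strengthens the conclusion of \cite[Theorem 1.1]{BOS} and assumes no differentiability of $\beta$.

\begin{theorem}\label{main}
Given $n$, $K$ and $g$, there is $\delta>0$ with the following property. Let $u\in C^{1,1}(B_2)$ be a critical point with $\|D^2u\|\le K$, and suppose that for some $r_0>0$
\begin{equation}\label{bmo}
\fint_Q|\beta-\beta_Q|\le\delta\qquad\text{for all cubes $Q\subset B_2$ of side at most $r_0$.}
\end{equation}
Then $u$ is smooth outside a relatively closed set $\Sigma_u$, which is empty for $n\le4$. For $n\ge5$ it is countably $(n-5)$-rectifiable, $\cH^{n-5}(\Sigma_u\cap B_1)\le C$, and
\begin{equation}\label{mink}
\big|\{x\in B_1:\dist(x,\Sigma_u)<\rho\}\big|+\big|\{x\in B_1:|D^3u(x)|>1/\rho\}\big|\le C\rho^5
\end{equation}
for all $\rho>0$, where $C=C(n,K,g,r_0)$. In particular $u\in W^{3,p}_{\rm loc}$ and $\beta\in W^{1,p}_{\rm loc}$ for every $p<5$.
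\end{theorem}

The solutions considered in \cite{BOS} are critical points with H\"older continuous angle \cite[Section 3.2 and Lemma 3.2]{BOS}. So the theorem applies locally to all of them, and in particular to special Lagrangian graphs. The cone of \cite[Theorem 1.4]{BOS}, multiplied by $\R^{n-5}$, has $\cH^{n-5}(\Sigma_u)>0$ and $D^3u\notin L^5_{\rm loc}$. Hence the estimates are optimal.

In Euclidean space, \eqref{bmo} is automatic in several situations.

\begin{theorem}\label{auto}
Let $u\in C^{1,1}(\cU)$ solve \eqref{flat}. Then $\beta$ is continuous, so that Theorem \ref{main} applies locally, in each of the following cases:
\begin{enumerate}
\item[(a)] $n=2$;
\item[(b)] there are constants $m\in\R$ and $\kappa>0$ such that, almost everywhere,
\[
0\le\beta-m\le\pi-\kappa+2\arctan\lambda_{\min}(D^2u).
\]
\end{enumerate}
Condition {\rm(b)} holds if $\beta\ge(n-2)\pi/2$. It also holds if $\|D^2u\|\le K$ and $\osc\beta<2\arctan(1/K)$.
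\end{theorem}

One would like to drop the hypothesis on the angle altogether. This is impossible in every dimension $n\ge3$, and the threshold $2\arctan(1/K)$ has the correct order.

\begin{theorem}\label{wild}
There is an absolute constant $C$ such that for every $n\ge3$ and $K\ge C$, equation \eqref{flat} has a solution $u\in C^{1,1}_{\rm loc}(\R^n)$ with
\[
\|D^2u\|\le K,\qquad\osc\beta\le C/K,
\]
which is not $C^2$ on any open set.
\end{theorem}

Equation \eqref{EL} expresses stationarity under Hamiltonians that depend only on $x$. We call $L_u$ \emph{Hamiltonian stationary} if its area is stationary under every smooth Hamiltonian $h(x,p)$ whose support meets $L_u$ in a compact set. The two notions agree when $\beta\in W^{1,2}$. By Theorem \ref{wild} and the next result, they differ in general.

\begin{theorem}\label{geom}
If $\|D^2u\|\le K$ and $L_u$ is Hamiltonian stationary, then $u$ is smooth outside a relatively closed set of Hausdorff dimension at most $n-c$, where $c=c(n,K,g)>0$. No hypothesis on $\beta$ is needed.
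\end{theorem}

We do not know whether this stronger notion of stationarity always implies \eqref{bmo} locally, and with it the bound $n-5$.

Earlier results for \eqref{EL} without a Sobolev angle restrict the whole Hessian. It is small in \cite[Theorem 1.1]{CW} and continuous in \cite{BCW}. In \cite{BS} it lies in a region where $f$ is uniformly convex. The two-dimensional theorem of Bhattacharya--Warren \cite{BW} and the supercritical theorem \cite[Theorem 1.2]{CW} start from a weakly harmonic angle. So does the recent work of Ding \cite{Ding} on Lagrangian currents. For special Lagrangian graphs the bound $n-5$ is due to Dimler \cite{Dim}.

Nowhere smooth critical points of specially designed quasiconvex and polyconvex integrands were found by M\"uller--\v Sver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz}. In Theorem \ref{wild} the integrand is prescribed. The analogous problem for the minimal surface system is the Lawson--Osserman conjecture, proved in the plane by Hirsch--Mooney--Tione \cite{HMT}. Theorems \ref{auto}(a) and \ref{wild} settle its analogue for \eqref{flat} in all dimensions. They do not address the original conjecture.

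\subsection{Overview of the proofs}
\subsubsection{Regularity results}
Subtracting a special Lagrangian calibration from the area turns \eqref{EL} into a double divergence equation for $\beta-\theta$, for any constant $\theta$. We linearize this equation around special Lagrangian graphs, which may be singular. A sharp function estimate, in the spirit of Caffarelli--Peral \cite{CP}, then gives H\"older continuity of $\beta$. Theorem \ref{auto}(b) also uses the Fabes--Stroock inequality. Part (a) uses quasiregular maps, as does \cite{HMT}, and a degree argument of the kind introduced by \v Sver\'ak \cite{Sv}. Once $\beta$ is H\"older continuous, we follow the method of Naber--Valtorta \cite{NV}. Theorem \ref{geom} combines a Hamiltonian version of Allard's tilt inequality with Evans' blow-up argument \cite{Ev} and the porosity idea of Kristensen--Mingione \cite{KM}.

\subsubsection{Nowhere smooth critical points}
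We use convex integration in Kirchheim's Baire category form \cite{Ki}. The new step is to find a closed chain of laminations, or $T_N$ configuration, for the area integrand. Near the vertical plane, the area degenerates to a rational integrand with an $SL(2,\R)$ symmetry. We find a chain which follows a periodic orbit of this group. The verification is a short computation by hand.

\subsection*{Organization}
Section \ref{s:not} fixes notation. Sections \ref{s:angle} and \ref{s:auto} concern the angle and prove Theorem \ref{auto}. Theorems \ref{main}, \ref{geom} and \ref{wild} are proved in Sections \ref{s:rect}, \ref{s:geom} and \ref{s:wild}.

\section{Notation and conventions}\label{s:not}

We write $Q_r(x)$ for the open cube of center $x$ and side $2r$, $TQ$ for the concentric dilate of a cube $Q$, and $w_Q$ for the mean of $w$ on $Q$. We set
\[
u_{x,r}(y)=r^{-2}\big(u(x+ry)-u(x)-rDu(x)\cdot y\big).
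\]
All potentials satisfy $\|D^2u\|\le K$, and constants may depend on $n,K,g$.

A metric compatible with the standard symplectic form can be written as
\[
g=\mathsf Y\,dx\cdot dx+\mathsf Y^{-1}(dp-\mathsf Z\,dx)\cdot(dp-\mathsf Z\,dx),
\]
with symmetric matrices $\mathsf Y(x,p)>0$ and $\mathsf Z(x,p)$. Since we work locally, we assume that $\mathsf Y,\mathsf Y^{-1},\mathsf Z$ and all their derivatives are bounded on $\R^{2n}$. With $\hat A=\mathsf Y^{-1/2}(A-\mathsf Z)\mathsf Y^{-1/2}$, the area integrand $f$ and the angle operator $\cF$ are given by
\[
fe^{i\cF}=\sqrt{\det\mathsf Y}\,\det(I+i\hat A),\qquad\cF=\tr\arctan\hat A .
\]
We put $\beta=\cF(x,Du,D^2u)$. A different choice of normalized $(n,0)$-form adds a Lipschitz function to $\beta$.

Let $a=f\cF_A$ and $b=f_A$. The matrix $a$ is uniformly positive for $\|A\|\le K$. A superscript $0$ means that $(x,p)$ is frozen at some point. The frozen structure becomes the standard one after a linear symplectic change of variables which preserves the vertical plane. Cofactor matrices of gradients are divergence free, so
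\begin{equation}\label{null}
\Div\big[e^{i\cF^0}(b^0+ia^0)\big](D^2v)=0\qquad\text{for every }v\in C^{1,1}.
\end{equation}
We call $v\in C^{1,1}$ \emph{special Lagrangian} if $\cF^0(D^2v)$ is constant. In that case $\Div a^0(D^2v)=0$ by \eqref{null}. We use three known facts.

\begin{enumerate}
\item[(F1)] A special Lagrangian $v$ is smooth, hence analytic, outside a closed set $\Sigma_v$ of dimension at most $n-5$, which is empty for $n\le4$ \cite[Theorem 1.1]{BOS}, \cite{Dim}.
\item[(F2)] Given a bound for $[\beta]_{C^{0,\alpha}}$, there are $\eps_0>0$ and $C$ as follows. Let $r\le\eps_0$, and let $P$ be a quadratic form with $\|D^2P\|\le K$ such that
\[
\|u_{x,r}-P\|_{L^\infty(B_1)}+|\cF(x,Du(x),D^2P)-\beta(x)|\le\eps_0 .
\]
Then $\|u_{x,r}\|_{C^{2,\alpha}(B_{1/2})}\le C$. This is the theorem of Savin and Fan, in the form of \cite[Proposition 4.2 and Section 4.2]{BOS}.
\item[(F3)] Critical points of class $C^{2,\alpha}$ are smooth, with interior estimates that are uniform under the rescalings above; cf.\ \cite{BCW}. Indeed, $fe^{i\cF}$ is affine on rank-one lines, so $f_{AA}[\xi\otimes\xi,\xi\otimes\xi]=(a\xi\cdot\xi)^2/f$. Thus Schauder theory applies to difference quotients of \eqref{EL}.
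\end{enumerate}

\section{The Lagrangian angle of a critical point}\label{s:angle}

\subsection{A double divergence equation}
For $\theta\in\R$ define, along the graph of $u$,
\[
E_\theta=\sin(\beta-\theta)\,a+\big(1-\cos(\beta-\theta)\big)\,b .
\]

\begin{lemma}\label{dd}
If $u$ is a critical point in $Q_r(x_0)$, then $\partial_{ij}(E_\theta+e)^{ij}=0$ there, for some matrix field with $|e|\le Cr$. In $\C^n$ one can take $e=0$.
\end{lemma}
\begin{proof}
We have $E_\theta=b-\Rea[e^{i(\beta-\theta)}(b+ia)]$. Freezing the second term at $(x_0,Du(x_0))$ changes it by $O(r)$ and makes it divergence free, by \eqref{null}. By \eqref{EL}, $\partial_{ij}b^{ij}=\sum_i\partial_if_{p_i}=\sum_i\partial_{ii}e_i$, where $e_i=O(r)$ is a primitive of $f_{p_i}$ in the variable $x_i$.
\end{proof}

\subsection{Linearization}
Let $u_j$ be critical points in $Q_{r_j}(x_j)$, with $r_j\to0$. Put $v_j=(u_j)_{x_j,r_j}$, and let $\beta_j(y)$ be the angle of $u_j$ at $x_j+r_jy$. Along a subsequence, the structures frozen at $(x_j,Du_j(x_j))$ converge, and $v_j\to v$ in $C^1(\overline{Q_1})$. Below, the superscript $0$ refers to the limit structure.

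\begin{lemma}\label{cpt}
If $\beta_j$ converges in $L^1(Q_1)$ to a constant $\theta$, then $D^2v_j\to D^2v$ in $L^2(Q_1)$ and $v$ is special Lagrangian.
\end{lemma}
\begin{proof}
Since $f^0e^{i\cF^0}$ is a linear combination of minors, it is weakly continuous. Hence
\[
\lim_j\int_{Q_1}f^0(D^2v_j)=\lim_j\int_{Q_1}\Rea\big[f^0e^{i(\cF^0-\theta)}\big](D^2v_j)\le\int_{Q_1}f^0(D^2v).
\]
Also $f^0=c\sqrt{1+|\mathbf m|^2}$, where $\mathbf m$ is the vector of minors of $\hat A$. This function of $\mathbf m$ is uniformly convex on bounded sets. So the minors converge strongly, and both claims follow.
\end{proof}

\begin{lemma}\label{lin}
Let $w_j=(\beta_j-\theta_j)/\lambda_j$, where $\theta_j\in\R$, $\lambda_j\to0$ and $r_j/\lambda_j\to0$. The last condition is not needed in $\C^n$. Suppose that either
\begin{enumerate}
\item[(i)] $w_j$ is bounded in $L^4(Q_1)$, or
\item[(ii)] $w_j\ge0$ and $w_j$ is bounded in $L^q(Q_1)$ for some $q>1$.
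\end{enumerate}
Then a subsequence converges in $L^1(Q_1)$ to a solution $w\in W^{1,2}_{\rm loc}(Q_1)$ of $\Div(\bar aDw)=0$, where $\bar a=a^0(D^2v)$.
\end{lemma}
\begin{proof}
We may assume that $\theta_j$ converges and $w_j\rightharpoonup w$. By Lemma \ref{cpt}, $E_{\theta_j}/\lambda_j=a_jw_j$, where $a_j\to\bar a$ boundedly and in measure. Lemma \ref{dd} gives $\partial_{kl}(\bar aw_j+e_j)^{kl}=0$, with $e_j\to0$ in $L^s$ for some $s>1$ close to $1$. Hence $\partial_{kl}(\bar a^{kl}w)=0$ in $Q_1$.

On a ball $B\Subset Q_1\setminus\Sigma_v$ the matrix $\bar a$ is smooth. The dual of the interior $W^{2,p}$ estimate gives
\[
\|w_j-w\|_{L^s(\frac12B)}\le C_B\big(\|e_j\|_{L^s(B)}+\|w_j-w\|_{W^{-1,s}(B)}\big)\to0 .
\]
By equi-integrability, $w_j\to w$ in $L^1(Q_1)$. Since $\Div\bar a=0$, the limit is a smooth solution of $\Div(\bar aDw)=0$ off $\Sigma_v$.

It remains to remove $\Sigma_v$, so let $n\ge5$ and $\eta\in C_c^\infty(Q_1)$. As $\cH^{n-4}(\Sigma_v)=0$, there are cutoffs $0\le\chi_l\le1$ which vanish near $\Sigma_v\cap\operatorname{spt}\eta$, with $\chi_l\to1$ a.e.\ and $\|D\chi_l\|_{L^4}\to0$. In case (i), the inequality
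\[
\int\chi_l^2\eta^2|Dw|^2\le C\int w^2|D(\chi_l\eta)|^2
\]
shows that $w\in W^{1,2}_{\rm loc}$. Testing with $\chi_l\eta$ shows that the equation holds across $\Sigma_v$.

In case (ii), put $w^t=\min(w,t)$. The same argument, applied to the bounded subsolution $t-w^t$, shows that $w^t$ is a $W^{1,2}_{\rm loc}$ supersolution in $Q_1$. The nonnegative measures
\[
\nu_t=-\Div(\bar aDw^t)=-\partial_{kl}(\bar a^{kl}w^t)
\]
tend to zero in distributions as $t\to\infty$, hence locally in mass. On a ball $B\Subset Q_1$, the solution $h_t$ with the boundary values of $w^t$ satisfies $\|w^t-h_t\|_{L^1(B)}\le C\nu_t(B)$. Thus $w$ is an $L^1$ limit of solutions, and so is a $W^{1,2}_{\rm loc}$ solution.
\end{proof}

\subsection{H\"older continuity}
Put
\[
\cO_q(Q)=\inf_{\theta\in\R}\Big(\fint_Q|\beta-\theta|^q\Big)^{1/q},\qquad\Phi(x,r)=\cO_5(Q_r(x)).
\]

\begin{proposition}\label{decay}
There are $T\ge2$, $\delta>0$ and $C$ such that, if $u$ is a critical point in $Q_{2Tr}(x)$ and $r\le\delta$, then
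\[
\Phi(x,r)\le\frac14\sup_{r\le t\le2Tr}\Phi(x,t)+Cr+C\Big(\frac{|\cW|}{|Q_r|}\Big)^{1/5}.
\]
Here $\cW$ is the union of the dyadic subcubes $Q$ of $Q_r(x)$ with $\cO_1(TQ)>\delta$. In $\C^n$ the term $Cr$ and the restriction on $r$ can be omitted.
\end{proposition}
\begin{proof}
We claim that for each $\eta>0$ there are $T,\delta$ such that, for $Q=Q_s(x')$ with $s\le\delta$,
\begin{equation}\label{onestep}
\cO_1(TQ)\le\delta\quad\Longrightarrow\quad\cO_1(Q)\le\eta\,\cO_4(TQ)+s/\delta .
\end{equation}
By De Giorgi's theorem we can fix $T$ so that $\osc_{Q_{1/T}}w<\eta$ for every $w$ as in Lemma \ref{lin} with $\fint_{Q_1}w^4\le1$. Suppose that \eqref{onestep} fails with $\delta=1/j$ for $u_j$ and $Q^j=Q_{s_j}(x_j)$. The angles are uniformly bounded, so $\lambda_j=\cO_4(TQ^j)\to0$. Also $js_j<\cO_1(Q^j)\le T^n\lambda_j$. Lemma \ref{lin}(i), applied on $TQ^j$, gives $\cO_1(Q^j)<\eta\lambda_j$ for some large $j$. This contradiction proves the claim. In $\C^n$ the term $s/\delta$ is not needed, and the statement is scale invariant.

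Let $\beta^\#(y)$ be the supremum of $\cO_1(Q)$ over the dyadic subcubes $Q\ni y$ of $Q_r(x)$. The local Fefferman--Stein inequality gives $\Phi(x,r)^5\le C_n\fint_{Q_r(x)}(\beta^\#)^5$. Let $\theta$ attain $\Phi(x,2r)$, and let $M$ be the uncentered maximal operator over cubes. For a dyadic subcube $Q=Q_s(x')$, either $TQ\subset Q_{2r}(x)$, or $Ts>r$ and $TQ\subset Q_{2Ts}(x)$. So \eqref{onestep} yields
\[
\beta^\#\le\eta\,M\big(|\beta-\theta|^4\mathbf 1_{Q_{2r}(x)}\big)^{1/4}+2^n\eta\sup_{r\le t\le2Tr}\Phi(x,t)+r/\delta+C\mathbf 1_\cW .
\]
Take $L^5$ norms, use the boundedness of $M$ on $L^{5/4}$, and choose $\eta=\eta(n)$ small.
\end{proof}

\begin{corollary}\label{holder}
If \eqref{bmo} holds with this $\delta$, then $[\beta]_{C^{0,\alpha}(B_{7/4})}\le C(n,K,g,r_0)$ for some $\alpha=\alpha(n,K,g)\in(0,1)$.
\end{corollary}
\begin{proof}
For small $r$ the set $\cW$ is empty. Thus $\Psi(r)=\sup_{t\le r}\Phi(x,t)$ satisfies $\Psi(r)\le\frac14\Psi(2Tr)+Cr$. Iterate this and apply Campanato's criterion.
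\end{proof}

\section{Automatic continuity of the angle in $\C^n$}\label{s:auto}

Let $\tan\theta_1,\dots,\tan\theta_n$ be the eigenvalues of $D^2u$, with $|\theta_j|<\pi/2$. The eigenvalues of $E_\theta$ are
\begin{equation}\label{eig}
2f\,\sin\frac{\beta-\theta}2\,\cos\theta_j\,\cos\Big(\theta_j-\frac{\beta-\theta}2\Big).
\end{equation}
The two sufficient conditions for (b) are easy to check. For the first, take $m=(n-2)\pi/2$ and use $\beta-2\min_j\theta_j\le n\arctan K<n\pi/2$. For the second, take $m=\operatorname{ess\,inf}\beta$ and use $\pi-2\arctan K=2\arctan(1/K)$.

\begin{proof}[Proof of Theorem \ref{auto}(b)]
Constants may now depend on $\kappa$. Put $\gamma=\beta-m$. By \eqref{eig}, $c\gamma I\le E_m\le C\gamma I$.

Fabes and Stroock \cite{FS} proved the following doubling and reverse H\"older inequality. If $w\ge0$ solves $\partial_{ij}(c^{ij}w)=0$ in $B_{8r}$, with smooth uniformly elliptic coefficients, then
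\[
\Big(\fint_{B_{2r}}w^{n/(n-1)}\Big)^{(n-1)/n}\le C\fint_{B_r}w,
\]
where $C$ depends only on $n$ and the ellipticity. Apply this with $(c^{ij}w)$ equal to a mollification of $E_m+\eps I$ and $w$ equal to its trace, and pass to the limit. Calling a cube $Q$ \emph{admissible} if $100nTQ\subset\cU$, we get
\begin{equation}\label{RH}
\Big(\fint_{2TQ}\gamma^{n/(n-1)}\Big)^{(n-1)/n}\le C\gamma_Q\qquad\text{for admissible }Q.
\end{equation}

\emph{Step 1.} There is $H\ge2$, and for each $\eps>0$ there is $\mu(\eps)>0$, with the following property. If $Q$ is admissible and $\gamma_Q\le\mu(\eps)$, then
\begin{equation}\label{harn}
\fint_Q|\gamma-\gamma_Qw|\le\eps\gamma_Q\qquad\text{for some function $w$ with }H^{-1}\le w\le H .
\end{equation}
Indeed, consider a sequence with $0<\gamma_Q\to0$. By \eqref{RH}, Lemma \ref{lin}(ii) applies to $\gamma/\gamma_Q$ on $2Q$. The limit is a nonnegative solution with mean one on $Q$, so Moser's Harnack inequality supplies $H$.

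\emph{Step 2.} Write $\bar\gamma(r)=\gamma_{Q_r(x)}$. We claim that there is $\mu_0>0$ such that, for admissible $Q_r(x)$,
\begin{equation}\label{half}
\bar\gamma(r)\le\mu_0\quad\Longrightarrow\quad\Phi(x,r)\le\tfrac12\sup_{r\le t\le2Tr}\Phi(x,t).
\end{equation}
We may assume $\bar\gamma=\bar\gamma(r)>0$. Let $\phi(t)=|\{M_d\gamma>t\}|$, where $M_d$ is the dyadic maximal operator of $Q_r(x)$. Since $\cO_1(TQ)\le\gamma_{TQ}\le C\gamma_Q$, we have $|\cW|\le\phi(c\delta)$.

Put $\Gamma=2^{n+1}H$ and $t_*=\min\{c\delta,2^{-n}\mu(\Gamma^{-6})\}$. For $\bar\gamma\le t\le t_*$, the maximal dyadic cubes with $\gamma_Q>t$ satisfy $\gamma_Q\le2^nt$. Use \eqref{harn} and the weak $(1,1)$ inequality in each of them. This gives $\phi(\Gamma t)\le\Gamma^{-6}\phi(t)$. If $2\bar\gamma\le t_*$, iteration yields
\[
|\cW|\le C\bar\gamma^6\phi(2\bar\gamma)\le C\bar\gamma\int_{Q_r(x)}|\gamma-\bar\gamma|^5\le C\bar\gamma\,|Q_r|\,\Phi(x,r)^5 .
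\]
For small $\mu_0$ the last term in Proposition \ref{decay} can therefore be absorbed, which proves \eqref{half}.

\emph{Step 3.} Fix $\alpha>0$ with $(2T)^\alpha<2$. Suppose that $Q_{r_2}(x)$ is admissible and that $\bar\gamma\le\mu_0$ on $[r_1,r_2]$. By \eqref{half}, the maximum of $r^{-\alpha}\Phi(x,r)$ on $[r_1,2Tr_2]$ is attained in $[r_2,2Tr_2]$. There $\Phi^5\le C\bar\gamma(r_2)$, by \eqref{RH} and the boundedness of $\gamma$. Summing over dyadic scales, we get
\begin{equation}\label{drift}
|\bar\gamma(r_1)-\bar\gamma(r)|\le C(r/r_2)^\alpha\,\bar\gamma(r_2)^{1/5}\qquad\text{for }r_1\le r\le r_2 .
\end{equation}
This has two consequences at a Lebesgue point $x$.

First, if $\bar\gamma(r_2)$ is small enough, continuity in $r_1$ shows that $\bar\gamma$ stays below $\mu_0$ on $(0,r_2]$. Hence $\gamma(x)\le C\bar\gamma(r_2)^{1/5}$.

Second, for each small $\mu>0$ there is $\nu\in(0,\mu)$ such that $\gamma(x)<\nu$ implies $\bar\gamma(r)<\mu$ for all admissible radii $r$. To see this, let $\sigma^\alpha=1/(4H)$ and $\mu\le\min\{\mu_0,\mu(\sigma^n/2H)\}$. Suppose that $r_2$ is the first radius with $\bar\gamma(r_2)=\mu$. By \eqref{harn}, $\bar\gamma(\sigma r)\ge\bar\gamma(r)/2H$ for $r\le r_2$. Letting $r_1\to0$ in \eqref{drift} gives
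\[
(2H)^{-i}\mu\le\bar\gamma(\sigma^ir_2)\le\gamma(x)+C(4H)^{-i}\qquad\text{for all }i\ge0 .
\]
For large $i=i(\mu)$ this is a positive lower bound for $\gamma(x)$, and we take $\nu$ below it.

\emph{Step 4.} By these two facts, for each $\eps>0$ there is $\nu>0$ such that, whenever $4Q$ is admissible, either $\gamma\le\eps$ a.e.\ in $Q$ or $\gamma\ge\nu$ a.e.\ in $Q$. In the second case (b) holds in $Q$ with $m+\nu$ in place of $m$ and the same $\kappa$. We then repeat the argument in a smaller concentric cube. This can happen at most $2\pi/\nu$ times. So every point has a neighborhood in which $\osc\beta\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{auto}(a)]
We work in a disc about $0$, with $Du(0)=0$. Let $|\theta|<\pi-2\arctan K$. By \eqref{eig}, both eigenvalues of $E_\theta$ have the sign of $\beta-\theta$ and are comparable to it.

The equation $\partial_{ij}E_0^{ij}=0$ is Saint-Venant's compatibility condition for $\cof E_0$. So there is $V_0\in W^{1,2}$ whose symmetric gradient is $\cof E_0$. Since $E_\theta=b+\cos\theta\cof D^2u-\sin\theta\,I$, the map
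\[
V_\theta=V_0+(\cos\theta-1)Du-x\sin\theta
\]
has symmetric gradient $\cof E_\theta$. Let $J$ be the rotation by $\pi/2$. For symmetric $S$ we have $\det(S+sJ)=\det S+s^2$. Therefore $V_\theta+\lambda Jx$ is quasiregular for every $\lambda\in\R$.

By Sto\"ilow's theorem \cite{AIM}, a quasiregular map $h$ is a holomorphic function of a quasiconformal homeomorphism. In particular it is continuous, and we normalize $V_0(0)=0$. If $h$ is nonconstant, its zeros are isolated and have positive index. If $h(0)=0$, quasisymmetry gives $\max_{\partial B_r}|h|\le C_h\min_{\partial B_r}|h|$ for small $r$.

We claim that $V_\theta(x)\cdot x\ne0$ on $\partial B_r$ for some $\theta$ and $r$. Suppose this fails for $\theta=0$ and all $r$. Then $V_0(x_r)+\lambda_rJx_r=0$ for some $x_r\in\partial B_r$ and $\lambda_r\in\R$. For large $|\lambda|$, the map $V_0+\lambda Jx$ has degree one on a fixed disc, so it vanishes there only at $0$. Hence $\lambda_r\to\lambda\in\R$ along a sequence $r\to0$. Along this sequence $h=V_0+\lambda Jx$ satisfies $|h(x_r)|=o(r)$, and so $\max_{\partial B_r}|h|=o(r)$. Thus $V_0\cdot x=o(r^2)$ on $\partial B_r$. For small fixed $\theta>0$ we have $K(1-\cos\theta)<\sin\theta$, so $V_\theta\cdot x<0$ on one of these circles. This proves the claim.

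For $y$ in a small disc $B'$ about $0$, the quantity $q(x,y)=(V_\theta(x)-V_\theta(y))\cdot(x-y)$ still has a fixed sign for $x\in\partial B_r$. For every $\lambda$, the map $x\mapsto V_\theta(x)-V_\theta(y)+\lambda J(x-y)$ then has degree one on $B_r$, so $y$ is its only zero. As $\lambda$ is arbitrary, $q(\cdot,y)$ does not vanish on the connected set $\overline{B_r}\setminus\{y\}$. Hence $V_\theta$ or $-V_\theta$ is monotone in $B'$, and $\beta-\theta$ has one sign there. Condition (b) now holds in $B'$, either for $u$ with $m=\theta$ or for $-u$ with $m=-\theta$.
\end{proof}

\section{Almost-monotonicity and rectifiability}\label{s:rect}

In this section $u$ is as in Theorem \ref{main}, so Corollary \ref{holder} applies. Constants may also depend on $r_0$. Define the regularity scale
\[
r_u(x)=\sup\{r\le1/4:\ u\in C^3(B_r(x)),\ |D^3u|\le1/r\text{ in }B_r(x)\},
\]
with $\sup\varnothing=0$. The set $\Sigma_u=\{r_u=0\}$ is closed, and $u$ is smooth outside it by (F3).

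Consider such solutions $u_j$, points $x_j\in B_1$ and radii $r_j\to0$. By Lemma \ref{cpt}, a subsequence of $(u_j)_{x_j,r_j}$ converges in $C^1_{\rm loc}\cap W^{2,2}_{\rm loc}$ to a special Lagrangian $v$ on $\R^n$. Moreover,
\begin{equation}\label{persist}
r_{u_j}(x_j)/r_j\to0\quad\Longrightarrow\quad0\in\Sigma_v .
\end{equation}
Indeed, if $v$ is smooth near $0$, then (F2) applies at scale $sr_j$ for a small fixed $s$, with $P$ the quadratic Taylor polynomial of $v$. Then (F3) gives $r_{u_j}(x_j)\ge csr_j$.

For $n\le4$, \eqref{persist} and (F1) show that $r_u\ge c$ in $B_1$. From now on $k=n-5\ge0$.

\subsection{The monotone quantity}
Let $y\in B_{3/2}$ and $q_y=(y,Du(y))$. Using the metric frozen at $q_y$, set
\[
\vartheta(y,r)=r^{-n}\int_{L_u}\phi\big(|q-q_y|^2/r^2\big)\,d\cH^n(q),\qquad\phi(t)=(1-t)_+^3,
\]
for small $r$. With $X=\phi(|q-q_y|^2/r^2)(q-q_y)$, differentiation gives
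\[
r\partial_r\vartheta=2r^{-n-2}\int_{L_u}|\phi'|\,|(q-q_y)^\perp|^2-r^{-n}\int_{L_u}\Div_{L_u}X .
\]
Let $\Omega^0$ be the frozen holomorphic volume form and $\beta^0=\cF^0(D^2u)$. By Stokes' theorem,
\[
0=\int_{L_u}\mathcal L_X\Omega^0=\int_{L_u}e^{i\beta^0}\big(\Div_{L_u}X-i\Div_{L_u}JX\big).
\]
On the support of $X$ we have $\beta^0=\beta(y)+O(r^\alpha)$, so $|\int\Div_{L_u}X|\le Cr^{n+\alpha}$. Fix large constants $\Lambda$ and $C_1$, and define
\[
\Theta(y,r)=\vartheta(y,\Lambda r)+C_1r^\alpha,\qquad W(y,r)=\Theta(y,r)-\Theta(y,r/2).
\]
Then $\Theta$ is positive, bounded, continuous and nondecreasing in $r$, and
\begin{equation}\label{mono}
\fint_{B_{2r}(y)}\big|Du(x)-Du(y)-D^2u(x)(x-y)\big|^2dx\le Cr^2W(y,r).
\end{equation}

\begin{lemma}\label{flatness}
There is $\eta_0>0$ as follows. If $x\in B_1$, $r\le\eta_0$ and $r_u(x)\le\eta_0r$, then there is a $k$-dimensional subspace $V$ such that
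\[
\dist(y-y',V)^2\le Cr^2\big(W(y,r)+W(y',r)\big)\qquad\text{for all }y,y'\in B_r(x).
\]
\end{lemma}
\begin{proof}
Consider the quadratic form $\mathcal Q(e)=\fint_{B_r(x)}|(D^2u-(D^2u)_{B_r(x)})e|^2$. Subtracting the vectors in \eqref{mono} for $y$ and $y'$ gives $\mathcal Q(y-y')\le Cr^2(W(y,r)+W(y',r))$. So it suffices to show that $\mathcal Q$ has at least five eigenvalues $\ge\eta_0$.

If this fails for a sequence $\eta_0\to0$, we obtain a limit $v$ with $0\in\Sigma_v$, such that $D^2v\,e$ is constant in $B_1$ for all $e$ in an $(n-4)$-dimensional subspace. Near $0$, the set $\Sigma_v$ is then invariant under small translations in this subspace. This contradicts (F1).
\end{proof}

For a measure $\mu$ let
\[
D_\mu(x,r)=\inf_Vr^{-k-2}\int_{B_r(x)}\dist(y,V)^2\,d\mu(y),
\]
where $V$ ranges over affine $k$-planes. Under the hypotheses of Lemma \ref{flatness},
\begin{equation}\label{beta}
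D_\mu(x,r)\le Cr^{-k}\int_{B_r(x)}\big(W(x,r)+W(y,r)\big)\,d\mu(y).
\end{equation}

\subsection{Packing and covering}
The discrete Reifenberg theorem \cite[Theorem 3.4]{NV} provides $\delta_R,C_R>0$, depending only on $n$, with the following property. Let $B_{r_i}(y_i)\subset B_{2t}(z)$ be disjoint balls and $\mu=\sum r_i^k\delta_{y_i}$. If
\begin{equation}\label{reif}
\int_{B_\rho(z')}\int_0^\rho D_\mu(y,s)\,\frac{ds}s\,d\mu(y)\le\delta_R\rho^k\qquad\text{whenever }B_\rho(z')\subset B_{2t}(z),
\end{equation}
then $\mu(B_t(z))\le C_Rt^k$.

\begin{lemma}\label{pack}
There are $\eta_1>0$ and $C_0$ as follows. Let $r\le\eta_0$, and let $B_{r_i}(y_i)$ be finitely many disjoint balls with $y_i\in B_1\cap B_r(x)$ and
\[
r_i\le r,\qquad r_u(y_i)\le\eta_0r_i,\qquad\Theta(y_i,r)-\Theta(y_i,r_i/2)\le\eta_1 .
\]
Then $\sum r_i^k\le C_0r^k$.
\end{lemma}
\begin{proof}
If $k=0$ and $\eta_1$ is small, two centers at distance $s\le r/2$ would contradict Lemma \ref{flatness} at radius $2s$. So let $k\ge1$, and put $\mu_t=\sum_{r_i\le t}r_i^k\delta_{y_i}$.

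We show that $\mu_t(B_t(z))\le C_Rt^k$ for all $z$ and all $t\le r/2$. This is trivial for $t<\min r_i$. Assume it for radii up to $t/2$. Covering by smaller balls, and counting the remaining large balls by disjointness, we get
\begin{equation}\label{crude}
\mu_s(B_{2s}(z'))\le C_ns^k\qquad\text{for all $z'$ and all }s\le2t .
\end{equation}
Let $\mu$ be the restriction of $\mu_t$ to $B_t(z)$. By disjointness, $D_\mu(y_i,s)$ vanishes for $s\le r_i$, and for $s>r_i$ it involves only atoms of $\mu_s$. By \eqref{beta}, \eqref{crude} and Fubini's theorem, the left side of \eqref{reif} is at most
\[
C\sum_{y_i\in B_{2\rho}(z'),\ r_i\le\rho}r_i^k\int_{r_i}^rW(y_i,s)\,\frac{ds}s\le C\eta_1\rho^k .
\]
For small $\eta_1$ this closes the induction. Finally, \eqref{crude} with $s=r$ is the assertion.
\end{proof}

\begin{lemma}\label{drop}
For each $\sigma\in(0,1/2)$ there is $\eta_2\in(0,\eta_0)$ as follows. If $x\in B_1$, $r\le\eta_2$, $r_u(x)\le\eta_2r$ and $\Theta(x,r/2)\le E-\eta_1$, then the set
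\[
\{y\in B_{5r}(x):\ \Theta(y,r)\le E,\ \Theta(y,\sigma r)>E-\eta_2\}
\]
lies within distance $\sigma r$ of an affine $(k-1)$-plane. For $k=0$ it is empty.
\end{lemma}
\begin{proof}
Otherwise, along a sequence $\eta_2\to0$, the set contains $k+1$ points, each at distance at least $\sigma r$ from the affine span of the previous ones. After rescaling we obtain a limit $v$ with $0\in\Sigma_v$, and points $y_0,\dots,y_k$ spanning an affine $k$-plane $V$.

By \eqref{mono}, $Dv(x)-Dv(y_l)=D^2v(x)(x-y_l)$ near $y_l$. Since $v$ is analytic on the connected set $\R^n\setminus\Sigma_v$, this identity holds a.e.\ in $\R^n$. Thus $L_v$ is a cone with respect to each point $(y_l,Dv(y_l))$, and it is invariant under translations along their affine span.

If $0\notin V$, then $\Sigma_v$ contains a $(k+1)$-dimensional half-plane, contrary to (F1). So $0\in V$. By the strong convergence, $\Theta(x,r/2)$ then has the same limit as $\Theta(\cdot,r)$ at the first of the chosen points. That limit is $\lim E$, a contradiction.
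\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We fix $\sigma$ below. For $\rho\le\eta_2$ let $S=\{y\in B_1:r_u(y)\le\eta_2\rho\}$. Let $N(F)$ be the least number of balls of radius $\rho$ that cover $F$. Define $\mathcal P(E)$ as the supremum of $N(F)(\rho/r)^k$ over all $r\in[\rho,\eta_2]$, all $x$, and all $F\subset S\cap B_r(x)$ on which $\Theta(\cdot,r)\le E$. This number is finite, and it vanishes for $E<0$.

Take such $F$ and $r$. For $y\in F$, let $r_y$ be the least $t\in[\rho,r]$ with $\Theta(y,t/2)\ge E-\eta_1$, and let $r_y=r$ if there is none. By Vitali's lemma there are disjoint balls $B_{r_i}(y_i)$, with $r_i=r_{y_i}$, such that the balls $B_{5r_i}(y_i)$ cover $F$. Boundedly many have $r_i=r$, and Lemma \ref{pack} applies to the rest. So $\sum r_i^k\le Cr^k$, with $C$ independent of $\sigma$.

If $r_i\le\rho/\sigma$, then $N(F\cap B_{5r_i}(y_i))\rho^k\le C_\sigma r_i^k$. Otherwise $\Theta(y_i,r_i/2)\le E-\eta_1$, and Lemma \ref{drop} applies. The points of $F\cap B_{5r_i}(y_i)$ with $\Theta(\cdot,\sigma r_i)>E-\eta_2$ are then covered by $C\sigma^{1-k}$ balls of radius $\sigma r_i$. The other points are covered by $C\sigma^{-n}$ such balls. Summing over $i$ gives
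\[
\mathcal P(E)\le C_\sigma+C\sigma\,\mathcal P(E)+C_\sigma\mathcal P(E-\eta_2).
\]
Choose $\sigma$ with $C\sigma\le1/2$. Since $\Theta$ is bounded, a bounded number of iterations yields
\begin{equation}\label{count}
N(S\cap B_r(x))\le C(r/\rho)^k\qquad\text{for }\rho\le r\le\eta_2 .
\end{equation}
Hence $|\{r_u\le\rho\}\cap B_1|\le C\rho^5$ for all $\rho>0$, which implies \eqref{mink}. As $\cH^{n-1}(\Sigma_u)=0$, the Sobolev regularity follows.

Letting $\rho\to0$ in \eqref{count} shows that the restriction $\mu$ of $\cH^k$ to $\Sigma_u\cap B_1$ satisfies $\mu(B_r(x))\le Cr^k$. By \eqref{beta} and Fubini's theorem,
\[
\int\!\!\int_0^{\eta_2}D_\mu(x,s)\,\frac{ds}s\,d\mu(x)\le C\int\!\!\int_0^{\eta_2}W(x,s)\,\frac{ds}s\,d\mu(x)<\infty .
\]
By Azzam--Tolsa \cite{AT}, a set of finite $\cH^k$ measure is rectifiable if the inner integral on the left is finite $\mu$-a.e. For $k=0$ the set is finite. The same argument applies near every point of $B_2$.
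\end{proof}

\section{$\eps$-regularity under ambient Hamiltonian variations}\label{s:geom}

\begin{proof}[Proof of Theorem \ref{geom}]
Given a ball $B_r(x_0)$, let $P$ be the quadratic polynomial such that $v=u-P$, $Dv$ and $D^2v$ have mean zero on it. Put $A_0=D^2P$ and
\[
\mathsf e(r)^2=\fint_{B_r(x_0)}|D^2v|^2,\qquad\mathsf l(r)^2=\fint_{B_r(x_0)}\frac{|Dv|^2}{r^2}+\frac{v^2}{r^4}\le C\mathsf e(r)^2 .
\]
We first show that
\begin{equation}\label{cacc}
\mathsf e(r/2)^2\le C\,\mathsf e(r)\big(\mathsf l(r)+r\big).
\end{equation}
Let $\chi$ be a standard cutoff between $B_{r/2}(x_0)$ and $B_r(x_0)$. We compute in linear coordinates in which $g$ is standard at $(x_0,Du(x_0))$. Use the Hamiltonian
\[
h(x,p)=\chi(x)\Big(v(x)+\tfrac12A_0(I+A_0^2)^{-1}(p-DP(x))\cdot(p-DP(x))\Big),
\]
which is allowed by mollification of $v$ and dominated convergence. Let $X(x)$ be the value of $(-h_p,h_x)$ at $(x,Du(x))$. Since $|Dv|\le Cr$,
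\[
DX=\chi\,\mathsf N\,D^2v+O\Big(\frac{|Dv|}r+\frac{|v|}{r^2}\Big),\qquad\mathsf N=\binom{-A_0}{I}(I+A_0^2)^{-1}.
\]
Put $\mathsf T(A)=f^0(A)\binom IA(I+A^2)^{-1}$. Stationarity gives
\[
\Big|\int\big(\mathsf T(D^2u)-\mathsf T(A_0)\big):DX\Big|\le Cr\int|DX| .
\]
Now \eqref{cacc} follows, because $\mathsf T(A_0)^T\mathsf N=0$ and
\[
\mathsf T(A):\mathsf N(A-A_0)=f^0(A)\tr\big[(I+A^2)^{-1}(A-A_0)(I+A_0^2)^{-1}(A-A_0)\big]\ge c|A-A_0|^2 .
\]

Next, take a sequence of solutions and balls with $\mathsf e_j=\mathsf e(r_j)\to0$ and $r_j/\mathsf e_j\to0$. Along a subsequence, $v_j(x_j+r_j\,\cdot)/(r_j^2\mathsf e_j)$ converges weakly in $W^{2,2}(B_1)$ and strongly in $W^{1,2}(B_1)$. The limit solves the linearization of \eqref{EL}. This is a constant coefficient equation, elliptic by (F3), so the limit satisfies interior $C^3$ estimates. Therefore $\lim\mathsf l(sr_j)/\mathsf e_j\le Cs$ for $s\le1/2$.

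By \eqref{cacc}, $\epsilon(s)=\limsup\mathsf e(sr_j)/\mathsf e_j$ satisfies $\epsilon(s/2)^2\le Cs\,\epsilon(s)$. By induction, $\epsilon(s)\le C's$ for dyadic $s$, with $C'$ independent of the sequence. Consequently there are $s,\eps_1>0$ such that
\[
\mathsf e(r)\le\eps_1\quad\Longrightarrow\quad\mathsf e(sr)\le\tfrac12\mathsf e(r)+r/\eps_1 .
\]
Iterate this at nearby centers, and use \eqref{cacc}, Campanato's criterion and (F3). It follows that $u$ is smooth in $B_{r/4}(x_0)$ whenever $\mathsf l(r)+r$ is small enough.

Finally, $\mathsf l(r)\le C\eps$ if $Du$ is uniformly within $\eps r$ of an affine map on $B_r(x_0)$. By the theorems of Rademacher and Arzel\`a--Ascoli, every ball of radius $R$ contains such a ball with $r\ge c(n,K,\eps)R$. So the singular set is porous, and its dimension is at most $n-c$.
\end{proof}

\section{Construction of nowhere smooth critical points}\label{s:wild}

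This section proves Theorem \ref{wild}. Adding variables on which $u$ does not depend preserves \eqref{flat}, so we take $n=3$. Letters are reused here with new meanings.

\subsection{A limit integrand}
For $A\in\Sym(3)$, let $A'$ be its upper left $2\times2$ block. On $\{\det A<0\}$ define
\[
f_0(A)=|\det A|\,\big(1+(A^{-1})_{33}\big)^2=-\frac{(\det A+\det A')^2}{\det A}.
\]
For $G=\eps\diag(\tau,\tau,1)$ and $\zeta=\det(A-iG)$, put
\[
f_{\eps,\tau}(A)=2\eps^{-2}\big(|\zeta|+\Rea\zeta\big)-2\det A'-\det A .
\]
We have $|\zeta|+\Rea\zeta=(\Ima\zeta)^2/(|\zeta|-\Rea\zeta)$. As $(\eps,\tau)\to0$, $\zeta\to\det A$ and $\eps^{-1}\Ima\zeta\to-\det A'$. Hence $f_{\eps,\tau}\to f_0$ smoothly on compact subsets of $\{\det A<0\}$.

Minors are null Lagrangians, and $|\zeta|=\det G\,|\det(I+iG^{-1/2}AG^{-1/2})|$. Therefore, for $w\in C^{1,1}_{\rm loc}$,
\begin{equation}\label{back}
\partial_{ij}\big(Df_{\eps,\tau}(D^2w)\big)^{ij}=0\quad\Longrightarrow\quad u(x)=w(G^{-1/2}x)\text{ solves \eqref{flat}}.
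\end{equation}

For an integrand $f$ and a unit vector $\xi$, define subsets of $\Sym(3)^2$ by
\[
\cK_f=\{(A,Df(A)):\det A<0\},\qquad\Lambda_\xi=\{(c\,\xi\otimes\xi,H):c\in\R,\ H\xi\cdot\xi=0\}.
\]
A \emph{leg} at $z=(A,R)$ is a point $\mathbf k\in\cK_f\cap(z+\Lambda_\xi)$ whose first component $A_1$ differs from $A$, such that on the segment $[A,A_1]$ the determinant is negative and $f$ has positive second derivative. Writing $A_1=A+c\,\xi\otimes\xi$, a leg is determined by the scalar equation
\[
\big(Df(A+c\,\xi\otimes\xi)-R\big)\xi\cdot\xi=0 .
\]
By the implicit function theorem, a leg persists with the same $\xi$ under small changes of $z$ and small $C^3$ changes of $f$. We obtain a local map $\mathbf k(z)$, and we set
\[
\Phi_t(z)=(1-t)z+t\,\mathbf k(z).
\]
The map $\mathbf k$ is locally constant along $\Lambda_\xi$, and $\mathbf k(z)-z\in\Lambda_\xi$. So $D\Phi_t$ is $1-t$ times the identity on $\Lambda_\xi$, and it induces the identity on the quotient. Thus $\Phi_t$ is a local diffeomorphism for $t<1$. By strict convexity on the segment, $\Phi_t(z)\notin\cK_f$ for $0\le t<1$.

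\subsection{A periodic orbit}
Let $P=\diag(1,1,-1)$ and $\Pi=\diag(0,0,1)$. We regard
\[
I'=\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad W=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
as $3\times3$ matrices by adding zeros. Let $\psi$ be a random variable taking the values $10,-5,-15$ with probabilities $\frac12,\frac14,\frac14$. Then
\[
\mathbb E\psi=0,\qquad m:=\mathbb E\psi^2=\tfrac{225}2,\qquad\mathbb E\psi^3=-375=-\tfrac{10}3m .
\]
Define
\[
a=\frac m3,\quad r=\sqrt{\mathbb E\psi^4+am}>148,\quad R=aP+rZ,\quad z_0=(P,R),\quad\Omega=\frac mr\Big(J-\frac12Z\Big).
\]
The block $\Omega'$ has zero trace and positive determinant. So $S_h=e^{h\Omega}$ is periodic in $h$ and belongs to $SL(2,\R)\times\{1\}$. The linear maps
\[
g_h(A,H)=(S_h^{-T}AS_h^{-1},\,S_hHS_h^T)
\]
preserve $\det A$ and $\det A'$. Hence they preserve $\cK_{f_0}$ and take legs to legs. Since $JZ-ZJ=-2W$, the closed orbit $g_hz_0$ has initial velocity
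\begin{equation}\label{vel}
\dot z=\big(-\Omega^TP-P\Omega,\ \Omega R+R\Omega^T\big)=\Big(\frac mrZ,\ -mI'-\frac{am}rZ-2mW\Big).
\end{equation}

\begin{proposition}\label{cone}
For $f=f_0$, the vector $\dot z$ lies in the interior of the convex cone generated by the vectors $\mathbf k-z_0$, where $\mathbf k$ ranges over the legs at $z_0$.
\end{proposition}
\begin{proof}
\emph{Step 1: the legs.} Let $D$ be symmetric of rank one, with $\psi:=D_{33}\ne0$ and $X:=\tr(PD)<1$. Then
\[
A=(P-D)^{-1}=P+\frac{PDP}{1-X},\qquad\det A=-\frac1{1-X}.
\]
Here $PDP$ is a multiple of $\xi\otimes\xi$ with $\xi_3\ne0$. On the segment $[P,A]$ we have $f_0(P+c\,\xi\otimes\xi)=c^2\xi_3^4/(1+cP\xi\cdot\xi)$, which has positive second derivative. With $N=A^{-1}$,
\[
Df_0(A)=|\det A|\big[(1+N_{33})^2N-2(1+N_{33})N\Pi N\big].
\]
Using $1+N_{33}=-\psi$ and $D\Pi D=\psi D$, we find that $\mathbf k=(A,Df_0(A))$ satisfies
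\begin{equation}\label{leg}
(1-X)(\mathbf k-z_0)=\Big(PDP,\ \psi^2(P+D)+2\psi(\Pi+\Pi D+D\Pi)-(1-X)R\Big).
\end{equation}
The point $\mathbf k$ is a leg exactly when these two components are orthogonal. The inner products of $PDP$ with $P$, $D$, $\Pi$, $\Pi D$ are $X$, $X^2$, $\psi$, $-\psi X$. After division by $1-X$, the condition becomes
\begin{equation}\label{legeq}
aX+r(D_{11}-D_{22})=\psi^2(2-X).
\end{equation}

\emph{Step 2: $\dot z$ is an average over twelve legs.} Take $D=\psi\,e\otimes e$, with $e=(\cos\alpha,\sin\alpha,1)$ and $\psi\in\{10,-5,-15\}$. Then $X=0$, and \eqref{legeq} reads $\cos2\alpha=2\psi/r$. For each $\psi$ there are four solutions $\alpha$, which differ by the signs of $\cos\alpha$ and $\sin\alpha$. They satisfy
\[
D'=\frac\psi2I'+\frac{\psi^2}rZ+D_{12}W,\qquad|D_{12}|=\tfrac12|\psi\sin2\alpha|>\tfrac25|\psi| .
\]
So we can give the four solutions positive conditional probabilities, invariant under $\alpha\mapsto\alpha+\pi$, such that the conditional mean of $D_{12}$ is $2,2,-6$ for $\psi=10,-5,-15$ respectively. Then $\mathbb ED_{12}=0$ and $\mathbb E[\psi^2D_{12}]=-225=-2m$.

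Now average \eqref{leg}. The $(1,3)$ and $(2,3)$ entries vanish by symmetry, and the first component has mean $(m/r)Z$. In the second component, the $(3,3)$ entry has mean $\mathbb E\psi^3+3m+a=0$. Its upper block has mean
\[
\Big(m+\frac12\mathbb E\psi^3-a\Big)I'+\Big(\frac{\mathbb E\psi^4}r-r\Big)Z-2mW=-mI'-\frac{am}rZ-2mW .
\]
This agrees with \eqref{vel}.

\emph{Step 3: interiority.} Suppose that $\dot z$ is not an interior point. Then some linear functional $\ell\ne0$ is nonnegative on the vectors \eqref{leg} for all legs, and $\ell(\dot z)\le0$. By Step 2, $\ell$ vanishes at our twelve legs.

The terms $PDP$, $2\psi\Pi$ and $XR$ in \eqref{leg} are linear in $D$. So, for some pair $(L,M)\ne0$ of symmetric matrices, the value of $\ell$ on \eqref{leg} is
\[
2D_{12}(L_{12}+M_{12}\psi^2)+2\sum_{i=1}^2D_{i3}\big(L_{i3}+M_{i3}(\psi^2+2\psi)\big)+\ell_0,
\]
where, with $x=D_{11}$ and $y=D_{22}$,
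\begin{align*}
\ell_0={}&x(L_{11}+M_{11}\psi^2)+y(L_{22}+M_{22}\psi^2)+L_{33}\psi\\
&+M_{11}(\psi^2-a-r)+M_{22}(\psi^2-a+r)+M_{33}(\psi^3+3\psi^2+a).
\end{align*}
The four sign choices show that $\ell_0$ and the three other terms vanish separately at the twelve legs. Each of $\psi^2$ and $\psi^2+2\psi$ takes three distinct values there. Hence $L$ and $M$ are diagonal.

Near each of the twelve legs, the legs are parametrized by the surface \eqref{legeq} in the variables $(x,y,\psi)$, namely
\begin{equation}\label{surf}
(a+r+\psi^2)\,x+(a-r+\psi^2)\,y=\psi^3+2\psi^2+a\psi .
\end{equation}
On this surface $\ell_0$ has a local minimum, equal to zero, at three points. Varying $(x,y)$ with $\psi$ fixed gives
\[
(L_{11}+M_{11}s)(a-r+s)=(L_{22}+M_{22}s)(a+r+s)
\]
for $s=25,100,225$, hence for all $s$. Since $r\ne0$, there is $\lambda$ such that $L_{11}+M_{11}s=\lambda(a+r+s)$ and $L_{22}+M_{22}s=\lambda(a-r+s)$ for all $s$. On \eqref{surf} we then have
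\[
\ell_0=\lambda(\psi^3+4\psi^2+a\psi-2a)+L_{33}\psi+M_{33}(\psi^3+3\psi^2+a).
\]
This cubic has three double zeros, so it vanishes identically. Thus $\lambda+M_{33}=4\lambda+3M_{33}=0$. It follows that $\lambda=M_{33}=L_{33}=0$, so $(L,M)=0$. This is a contradiction.
\end{proof}

\subsection{Closing the chain}

\begin{proposition}\label{open}
There is a compact set $\mathcal A$ of matrices of signature $(2,1)$ such that the following holds for $f=f_{\eps,\tau}$, whenever $\eps$ and $\tau$ are small. There is a nonempty bounded open set $\cO\subset\mathcal A\times\Sym(3)$, disjoint from $\cK_f$. For every $z\in\cO$ and $\eta>0$, the mass $\delta_z$ can be turned into a measure $\nu$ with $\int\dist(\cdot,\cK_f)\,d\nu<\eta$ by finitely many barycenter-preserving splittings. Each splitting takes place along a closed segment in $\cO$ whose direction lies in some $\Lambda_\xi$.
\end{proposition}
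\begin{proof}
First let $f=f_0$. By Proposition \ref{cone}, there are finitely many legs $\mathbf k_i$ and numbers $s_i>0$ such that $\dot z=\sum s_i(\mathbf k_i-z_0)$ and the vectors $\mathbf k_i-z_0$ span $\Sym(3)^2$. The map
\[
\Psi(\mathbf t)=\cdots\circ\Phi^2_{t_2}\circ\Phi^1_{t_1}(z_0)
\]
is then a submersion at $\mathbf t=0$, and $D\Psi(0)\mathbf s=\dot z$. So $\Psi(\mathbf t(h))=g_hz_0$ for a curve $\mathbf t(h)=h\mathbf s+o(h)$.

Choose $h>0$ to be the period of $g_h$ divided by a large integer. Then all $t_i(h)$ lie in $(0,1)$, and $\Psi$ is a submersion at $\mathbf t(h)$. Follow this chain by its images under $g_h,g_{2h},\dots$ until the orbit closes. After relabeling, we get
\[
\Phi^N_{t_N}\circ\cdots\circ\Phi^1_{t_1}(z_0)=z_0,\qquad0<t_i<1 .
\]
The left side is a submersion in $(t_1,\dots,t_N)$, because the first block is one and each later map is a local diffeomorphism.

Now let $f$ be close to $f_0$, and use the perturbed legs. Choose small open intervals $I_i\Subset(0,1)$ about $t_i$, and then a small open ball $\cV_0$ about $z_0$. Define open sets
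\[
\cV_i=\bigcup_{t\in I_i}\Phi^i_t(\cV_{i-1}),\qquad\cO=\bigcup_{i=1}^N\ \bigcup_{0\le t<1}\Phi^i_t(\cV_{i-1}).
\]
By the submersion property, $\cV_0\subset\cV_N$ for all $f$ sufficiently close to $f_0$. The set $\cO$ is disjoint from $\cK_f$. Its first components lie near a connected finite union of segments in $\{\det A<0\}$ which contains $P$. This gives $\mathcal A$.

Let $z=\Phi^i_t(z')\in\cO$, with $z'\in\cV_{i-1}$. Split it between $z'$ and $\Phi^i_{t'}(z')$, where $t'$ is close to $1$. The second point is as close to $\cK_f$ as we wish. Taking indices modulo $N$, the first point has the form $\Phi^{i-1}_{t}(z'')$ with $t\in I_{i-1}$, so we can repeat. At each further step, the mass not yet near $\cK_f$ decreases by a fixed factor.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Fix a small $\tau$, let $\eps$ be small, and take $f$ and $\cO$ from Proposition \ref{open}.

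We first realize a single splitting. Suppose $[z_-,z_+]\subset\cO$, $z_+-z_-=(c\,\xi\otimes\xi,H)\in\Lambda_\xi$, and $z=\lambda z_++(1-\lambda)z_-$. For a smooth function $\phi$ put
\[
\mathcal L\phi=\big(cD^2\phi,\ (\Delta\phi)H-(H:D^2\phi)I\big).
\]
The double divergence of the second component vanishes. Take $\phi=j^{-2}\chi(x)\,s(j\xi\cdot x)$, where $\chi$ is a cutoff in the unit cube and $s$ is smooth and periodic with $-\lambda\le s''\le1-\lambda$. Then
\[
\mathcal L\phi=\chi\,s''(j\xi\cdot x)\,(z_+-z_-)+O(1/j),
\]
with no error where $\chi\equiv1$. For suitable $\chi$, $s$ and $j$, the field $z+\mathcal L\phi$ takes values in $\cO$. It equals $z_+$ and $z_-$ on open sets of measure arbitrarily close to $\lambda$ and $1-\lambda$.

We iterate this inside those open sets, following Proposition \ref{open}. For each $z\in\cO$ and $\eta>0$ we obtain smooth $\varphi$ and $\Xi$, compactly supported in the unit cube, such that
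\begin{equation}\label{block}
\partial_{ij}\Xi^{ij}=0,\quad\int\Xi=0,\quad z+(D^2\varphi,\Xi)\in\cO,\quad\fint\dist\big(z+(D^2\varphi,\Xi),\cK_f\big)<\eta .
\end{equation}
Since $\cO$ is open, the same pair works for all points near $z$.

Let $\mathcal X_0$ be the set of fields $z_0+(D^2\varphi,\Xi)$ with values in $\cO$, where $\varphi$ and $\Xi$ are smooth and $\mathbb Z^3$-periodic and $\partial_{ij}\Xi^{ij}=0$. Its weak closure $\mathcal X$ in $L^2(\R^3/\mathbb Z^3)$ is a nonempty compact metrizable space.

Given $z\in\mathcal X_0$ and $\eta>0$, finitely many pairs \eqref{block} serve its whole compact range. Inserting rescaled copies of them in the cubes of a fine grid gives elements of $\mathcal X_0$ that are weakly as close to $z$ as we wish, and whose mean distance to $\cK_f$ is below $2\eta$. Hence every $z\in\mathcal X$ is a weak limit of fields $z_j\in\mathcal X_0$ with $\int\dist(z_j,\cK_f)\to0$.

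The identity map from $\mathcal X$ to strong $L^2$ is a pointwise limit of continuous maps, namely mollifications. So its points of continuity form a residual set. At such a point $z_j\to z$ strongly, and therefore $z\in\cK_f\cap\overline\cO$ a.e.

For a rational ball $B$ and $l\in\mathbb N$, consider the fields in $\mathcal X$ which are $l$-Lipschitz on $B$ and take values in $\cK_f\cap\overline\cO$ there. They form a closed set disjoint from the dense set $\mathcal X_0$, so this set is nowhere dense. By Baire's theorem, some point of continuity avoids all these sets. It has the form $(D^2w,Df(D^2w))$, where $D^2w\in\mathcal A$ a.e., $\partial_{ij}(Df(D^2w))^{ij}=0$, and $w$ is not $C^3$ on any open set.

By \eqref{back}, $u(x)=w(G^{-1/2}x)$ solves \eqref{flat}. If $u$ were $C^2$ on an open set, it would be smooth there by Theorem \ref{main}. So $u$ is nowhere $C^2$. Finally, $\eps D^2u$ ranges in a compact set of matrices of signature $(2,1)$ which does not depend on $\eps$. Thus $\|D^2u\|\le C_1/\eps$ and $|\beta-\pi/2|\le C_1\eps$. Taking $\eps=C_1/K$ completes the proof.
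\end{proof}

\end{document}
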